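\documentclass[11pt,letterpaper,oneside,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,mathtools}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\wt}{\widetilde}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title[Density theorems beyond three quarters]{Density theorems beyond three quarters for automorphic $L$-functions in all aspects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11M26, 11F66, 11F70}
\keywords{zero density estimate, Ramanujan conjecture, large values, Rankin--Selberg $L$-functions}

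\begin{abstract}
Let $S$ be a family of cuspidal representations of $\GL(n)$ over a number field, with arbitrary prescribed local types. Let $Q^2$ bound the conductors of the functions $L(s,\pi\times\wt\pi)$, so that $Q$ is the natural size of the family. We prove unconditionally that, for $\sigma>3/4$, a Dirichlet polynomial of length $L$ reaches the size $L^{\sigma}$ at no more than about $(QL)^{2(1-\sigma)}$ members of $S$. It follows that at most about $Q^{1-2\theta}$ members violate the Ramanujan conjecture by $\theta>1/4$ at any given place. It also gives a zero density estimate for $L(s,\pi\times\wt\pi_0)$ in which $Q$ has the exponent $2(1-\sigma)$ of the density hypothesis.
\end{abstract}
\maketitle

\section{Introduction}\label{intro}

This article bounds the number of automorphic $L$-functions in a family that can fail the Riemann hypothesis, or the Ramanujan conjecture, by more than $1/4$.

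Let $K$ be a number field. Let $\fF_n$ be the set of unitary cuspidal representations of $\GL_n(\mathbb{A}_K)$ whose central character is trivial on the positive reals. At each place $v$, the component $\pi_v$ of $\pi\in\fF_n$ is parabolically induced from
\begin{equation}\label{local}
\delta_{v,1}|\det|_v^{z_{v,1}(\pi)}\otimes\dots\otimes\delta_{v,r_v}|\det|_v^{z_{v,r_v}(\pi)},
\end{equation}
where the $\delta_{v,j}$ are unitary discrete series. We put $\theta_v(\pi)=\max_j|\Re z_{v,j}(\pi)|$. The Ramanujan conjecture predicts that this is $0$.

We say that $S\subset\fF_n$ has \emph{fixed type} if, at every place, the $\delta_{v,j}$ can be chosen independently of $\pi\in S$, with $|\Im z_{v,j}(\pi)|\le1$ when $v$ is archimedean. For such a set, $C\ge2$ and $Q\ge2$ denote any numbers that bound the analytic conductors as follows:
\begin{equation}\label{def-Q}
C(\pi)\le C,\qquad C(\pi\times\wt\pi)\le Q^2\qquad(\pi\in S).
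\end{equation}
In the standard examples over $\mathbb{Q}$, the number $Q$ is the size of the family predicted by the Plancherel measure.
\begin{itemize}
\item The forms of squarefree conductor $q$, trivial central character and bounded archimedean parameters fall into $O(1)$ sets of fixed type, with $Q\asymp q^{n-1}$.
\item The spherical forms of level one with spectral parameter in the unit ball about $(i\nu_1,\dots,i\nu_n)$ have $Q\asymp\prod_{j<k}(1+|\nu_j-\nu_k|)$.
\end{itemize}
Supercuspidal components of any depth, varying weights and mixtures of all these aspects are also allowed.

\begin{thm}\label{thm-LV}
Let $S\subset\fF_n$ have fixed type. Let $3/4<\sigma<1$, $\kappa>0$ and $L\ge(QC)^{\kappa}$, and let $a(\fn)$ be complex numbers with $\sum|a(\fn)|^2\le L$. Then
\[
\#\Big\{\pi\in S:\ \Big|\sum_{L<\Nm\fn\le2L}a(\fn)\lambda_\pi(\fn)\Big|\ge L^{\sigma}\Big\}
\ll_{K,n,\sigma,\kappa,\ep}(QL)^{2(1-\sigma)}(QCL)^{\ep}.
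\]
\end{thm}

\begin{thm}\label{thm-Ram}
Let $S\subset\fF_n$ have fixed type, let $v$ be any place of $K$, and let $1/4<\theta<1/2$. Then
\[
\#\{\pi\in S:\ \theta_v(\pi)\ge\theta\}\ll_{K,n,v,\theta,\ep}Q^{1-2\theta}(QC)^{\ep}.
\]
\end{thm}

Write $N(\sigma,T;\pi\times\wt\pi_0)$ for the number of zeros $\beta+i\gamma$ of $L(s,\pi\times\wt\pi_0)$ with $\beta\ge\sigma$ and $|\gamma|\le T$.

\begin{thm}\label{thm-zeros}
Let $S\subset\fF_n$ have fixed type, let $\pi_0\in\fF_{n_0}$ satisfy $C(\pi_0)\le C$, and let $T\ge1$. Let $D$ bound the analytic conductor of $L(\frac12+it,\pi\times\wt\pi_0)$ for $\pi\in S$ and $|t|\le T$. For $3/4<\sigma<1$,
\[
\sum_{\pi\in S}N(\sigma,T;\pi\times\wt\pi_0)\ll_{K,n,n_0,\sigma,\ep}T\,Q^{2(1-\sigma)}D^{(1-\sigma)/\sigma}(QCD)^{\ep}.
\]
\end{thm}

For instance, in the first example above, with $\pi_0$ trivial and $T$ bounded, all but $O(q^{(2n-2+1/\sigma)(1-\sigma)+\ep})$ of the functions $L(s,\pi)$ are free of zeros in $\Re s\ge\sigma$, $|\Im s|\le T$. The density hypothesis asks for $q^{(2n-2)(1-\sigma)+\ep}$.

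For Dirichlet $L$-functions, regions of logarithmic width such as Kadiri's \cite{Kad} have recently been overtaken by the half-plane $\Re s>7/8$ of \cite{OAI}. This has been carried over to Hecke characters of finite order (see \cite{Liu}), and Alp\"oge has announced a proof of the Riemann hypothesis for Dirichlet $L$-functions (see the account in \cite{Sono}). For a general cusp form on $\GL(n)$ with $n\ge2$, the known regions still have logarithmic width, and \cite{Sono} describes the obstacles to a half-plane. We do not obtain a half-plane for any individual form. Our results concern families, they stop at $\sigma=3/4$, and Theorem \ref{thm-zeros} misses the density hypothesis by its factors involving $D$ and $T$. None of the recent results just mentioned is used.

Density theorems for $\GL(n)$ based on Rankin--Selberg theory start with Duke and Kowalski \cite{DK} and Kowalski and Michel \cite{KM}. They were strengthened, and freed from the Ramanujan conjecture, in \cite{BTZ}, \cite{HuT} and \cite{PT}. In our notation, this method gives a large sieve constant of the shape $N+Q|S|$. For local parameters it leads to the exponent $(1-2\theta)/(2\theta)$ of Lichtman and Pascadi \cite{LP}, which becomes trivial as $\theta$ approaches $1/4$. There Theorem \ref{thm-Ram} still saves the square root of the size of the family. The Kuznetsov formula covers all $\theta>0$ in particular families: for $\Gamma_0(q)$ with $q$ prime, Blomer \cite{Bl} obtains $q^{n-1-4\theta+\ep}$. Our bound $q^{(n-1)(1-2\theta)+\ep}$ is smaller for every $n\ge4$ and $\theta>1/4$. The line $\sigma=3/4$ is also where the method of Hal\'asz and Tur\'an \cite{HT} stops when the Lindel\"of hypothesis is assumed; see \cite{Pin} for a recent conditional result in that range.

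Here is how the proof goes. Let $\Delta(N)$ be the norm of the positive semidefinite matrix
\[
\Big(\sum_{N<\Nm\fn\le2N}\lambda_{\pi\times\wt\pi'}(\fn)\Big)_{\pi,\pi'\in S}.
\]
The term $Q|S|$ comes from estimating the entries one by one. But in a set of fixed type, the root number of $\pi\times\wt\pi'$ is a function of $\pi$ times a function of $\pi'$. The functional equation therefore acts on the whole matrix, and gives roughly
\begin{equation}\label{idea1}
\Delta(N)\lesssim N+\frac NQ\,\Delta\Big(\frac{Q^2}N\Big).
\end{equation}
Suppose now that a polynomial of length $L$ has size $L^{1/2+\theta}$ throughout $S$. Multiplying the dual sum by powers of this polynomial brings it back to length about $N$, with a gain:
\begin{equation}\label{idea2}
\Delta\Big(\frac{Q^2}N\Big)\lesssim\Big(\frac QN\Big)^{4\theta}\Delta(N).
\end{equation}
For $\theta>1/4$ and $N$ slightly larger than $Q$, these two inequalities force $\Delta(N)\lesssim N$.

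Several of these ingredients have been used before. Reflecting a sum and then lengthening it goes back to Huxley and Jutila (see \cite{Jut}). A functional equation with separable root numbers drives Heath-Brown's quadratic large sieve \cite{HB} and its descendants such as \cite{dF}, and Young \cite{You} uses the Rankin--Selberg functional equation in a large sieve for $\GL(3)$. The positivity in Lemma \ref{lem-pos} (i) and (iii) is essentially contained in \cite{BTZ}, \cite{HuT}, \cite{LP} and \cite{PT}. The trivial zero used in Section \ref{sec-arch} is that of Luo, Rudnick and Sarnak \cite{LRS}. Our contribution is to close the loop by \eqref{idea2}, using the polynomial whose large values are being counted.

\section{Known results about Rankin--Selberg $L$-functions}\label{known}

In this section $\pi\in\fF_n$ and $\pi'\in\fF_{n'}$. We write $\lambda_{\pi\times\wt\pi'}(\fn)$ and $\mu_{\pi\times\wt\pi'}(\fn)$ for the Dirichlet coefficients of the finite part $L(s,\pi\times\wt\pi')$ and of its reciprocal. Sections \ref{sec-local} and \ref{sec-FE} are standard; see \cite{JPSS} and the survey \cite{Cog}.

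\subsection{Local factors}\label{sec-local}
By \cite{LRS} and \cite{MS}, at every place
\begin{equation}\label{LRS}
\theta_v(\pi)\le\frac12-\frac1{n^2+1}.
\end{equation}
Since $\pi_v$ is unitary, its contragredient is its complex conjugate. In particular, the numbers $\Re z_{v,j}(\pi)$ are symmetric about $0$. With the subscript $v$ dropped from the data \eqref{local},
\begin{equation}\label{mult}
L_v(s,\pi\times\wt\pi')=\prod_{i,j}L\big(s+z_i(\pi)+\overline{z_j(\pi')},\ \delta_i\times\wt\delta_j'\big),
\end{equation}
and the same formula holds for $\varepsilon$-factors. For $\wt\pi\times\pi'$, one replaces $\delta_i\times\wt\delta'_j$ by its dual and the shift by its negative. We use the standard additive character. Then a local $\varepsilon$-factor is a monomial in $\Nm\fp^{-s}$ at a prime $\fp$, and is constant in $s$ at an archimedean place.

At an archimedean place, $L(s,\delta\times\wt\delta')$ is a product of factors $\Gamma_\R(s+k)$ with $\Re k\ge0$. If $\delta=\delta'$, then $k=0$ occurs.

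At a prime $\fp$, fix one unitary supercuspidal $\tau$ in each class modulo unramified twists, and let $e(\tau)$ be the number of unramified characters that fix it. After a change in $\Im z_j$, each $\delta_j$ is a generalized Steinberg representation $\mathrm{St}(\tau_j,a_j)$. We have
\begin{equation}\label{Steinberg}
L\big(s,\mathrm{St}(\tau,a)\times\wt{\mathrm{St}}(\tau',b)\big)=
\prod_{l=1}^{\min(a,b)}\Big(1-\Nm\fp^{-e(\tau)(s+\frac{a+b}2-l)}\Big)^{-1}\quad\text{if }\tau=\tau',
\end{equation}
and this factor is $1$ if $\tau\ne\tau'$.

\subsection{The functional equation}\label{sec-FE}
Write $L_\infty(s,\pi\times\wt\pi')=\prod_\iota\Gamma_\R(s+\mu_\iota)$. The product $L_\infty L$ is entire if $\pi\ne\pi'$. If $\pi=\pi'$, its only poles are simple ones at $0$ and $1$, and $L$ itself has only the pole at $1$. The function $L$ grows polynomially in vertical strips, and
\begin{equation}\label{FE}
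L(s,\pi\times\wt\pi')=W(\pi,\pi')\,q(\pi,\pi')^{\frac12-s}\,
\frac{L_\infty(1-s,\wt\pi\times\pi')}{L_\infty(s,\pi\times\wt\pi')}\,L(1-s,\wt\pi\times\pi').
\end{equation}
Here $|W(\pi,\pi')|=1$ and $q(\pi,\pi')$ is a positive integer. The coefficients and the parameters $\mu_\iota$ of $\wt\pi\times\pi'$ are the complex conjugates of those of $\pi\times\wt\pi'$. The analytic conductor at height $t$ is
\[
C(\pi\times\wt\pi',t)=q(\pi,\pi')\prod_\iota(3+|\mu_\iota+it|).
\]
We omit $t$ when it is $0$, and $\pi'$ when it is trivial.

\subsection{Upper bounds}
Let $C(\pi),C(\pi')\le C$. Li's theorem \cite{Li} gives, without any hypothesis,
\begin{equation}\label{Li}
\operatorname*{Res}_{s=1}L(s,\pi\times\wt\pi)\ll C^{\ep},\qquad
\sum_{\fn}\frac{\lambda_{\pi\times\wt\pi}(\fn)}{\Nm\fn^{1+\ep}}\ll C^{\ep}.
\end{equation}
We also use two standard consequences (see \cite{HuT}). For $\pi\ne\pi'$ and $0\le x\le1$,
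\begin{equation}\label{convexity}
L(x+it,\pi\times\wt\pi')\ll C^{\ep}\,C(\pi\times\wt\pi',t)^{\frac{1-x}2+\ep}.
\end{equation}
For all $\pi,\pi'$, the zeros $\beta+i\gamma$ of $L(s,\pi\times\wt\pi')$ satisfy
\begin{equation}\label{window}
\#\{\beta\ge1/2,\ |\gamma-t|\le1\}\ll\log\big(C\cdot C(\pi\times\wt\pi',t)\big).
\end{equation}
Finally, by \cite{Bru} (see also the appendix to \cite{BTZ}),
\begin{equation}\label{count}
\#\{\pi\in\fF_n:\ C(\pi)\le C\}\ll C^{O(1)}.
\end{equation}

\section{Setting up the argument}\label{setup}

\subsection{Notation}\label{notation}
Let $S$ have fixed type, and let $A$ be a large constant. As $Q$ is only an upper bound, we may multiply it by $(CL)^{1/A}$, $C^{1/A}$ or $(CD)^{1/A}$, according to the theorem being proved. For large $A$ the cost is absorbed by the factor with exponent $\ep$. We therefore assume
\[
C,\ D\le Q^A,\qquad Q^{1/A}\le L\le Q^A .
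\]
By \eqref{count}, $|S|\ll Q^{O(1)}$. By \eqref{count} and \eqref{window}, we may also assume that $Q$ is large.

From now on, $\eta>0$ is small in terms of $A$ and of $\sigma$ or $\theta$, and $\ep>0$ is small in terms of $\eta$. Constants implied by $\ll$ may depend on all these parameters. Those in exponents $O(\ep)$ and $O(\eta)$ depend only on $A$, $K$, $n$, $n_0$.

Matrices are indexed by $S\times S$, and $\|\cdot\|$ is the operator norm. We write $M\circ M'$ for the entrywise product, and $M\preceq M'$ when $M'-M$ is positive semidefinite. By Schur's product theorem, inequalities $0\preceq M\preceq M'$ may be multiplied together entrywise. If $M_i\succeq0$ and $|c_i|\le1$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{phases}
\Big\|\sum_ic_iM_i\Big\|\le\Big\|\sum_iM_i\Big\|.
\end{equation}
For $N\ge1/2$ we put
\[
\Lambda_\fn=\big(\lambda_{\pi\times\wt\pi'}(\fn)\big)_{\pi,\pi'},\qquad
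G(N)=\sum_{N<\Nm\fn\le2N}\Lambda_\fn,\qquad\Delta(N)=\|G(N)\|.
\]
All the entries of $G(1/2)$ equal $1$, so $\Delta(1/2)=|S|$.

\subsection{Positivity}
Let $d(\fn)$ be the divisor function.

\begin{lem}\label{lem-pos}
For all integral ideals $\fm$ and $\fn$, the following hold.
\begin{enumerate}
\item[(i)] $\Lambda_\fn\succeq0$.
\item[(ii)] $\Lambda_\fm\circ\Lambda_\fn\preceq d(\fm\fn)^{4n^2}\Lambda_{\fm\fn}$.
\item[(iii)] Let $\pi_0\in\fF_{n_0}$. If $y$ is either of the vectors $(\lambda_{\pi\times\wt\pi_0}(\fn))_{\pi\in S}$ and $(\mu_{\pi\times\wt\pi_0}(\fn))_{\pi\in S}$, then $yy^*\preceq\lambda_{\pi_0\times\wt\pi_0}(\fn)\Lambda_\fn$.
\end{enumerate}
\end{lem}

The proof is in Section \ref{proof-pos}.

\subsection{Separating the archimedean parameters}
Let $z(\pi)\in\C^r$ be the vector of all the $z_{v,j}(\pi)$ with $v\mid\infty$. We call $S$ a \emph{cluster} with centre $\pi^0\in S$ if every coordinate of $z(\pi)-z(\pi^0)$ has modulus at most $\ep/8$, for all $\pi\in S$. A set of fixed type is a union of $O_\ep(1)$ clusters. For a cluster we put
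\[
\vartheta=\max_{v\mid\infty}\theta_v(\pi^0).
\]

\begin{lem}\label{lem-sep}
Let $S$ be a cluster. Let $g$ be holomorphic and bounded by $B$ on the polydisc of radius $\ep/4$ about $0\in\C^{2r}$. Let $E$ be the matrix with entries $g\big(z(\pi)-z(\pi^0),\overline{z(\pi')-z(\pi^0)}\big)$. Then $\|E\circ M\|\le4^rB\|M\|$ for every matrix $M$.
\end{lem}

\begin{proof}
In the Taylor series of $g$, a monomial of degree $k$ has coefficient at most $B(\ep/4)^{-k}$. It acts on $M$ by multiplication on the left and on the right by diagonal matrices, the product of whose norms is at most $(\ep/8)^k$. It remains to sum $B2^{-k}$ over the monomials in $2r$ variables.
\end{proof}

\subsection{A smooth weight and a reflection inequality}\label{sec-refl}
Fix a smooth function $V\ge0$ with compact support in $(0,\infty)$ and with $V\ge1$ on $[1,4]$. Its Mellin transform $\wt V$ is entire and decays rapidly in vertical strips.

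If $S$ is a cluster with $\vartheta>1/4$, choose $v\mid\infty$ and $i$ with $\Re z_{v,i}(\pi^0)=-\vartheta$, and put $w_\pi=-z_{v,i}(\pi)$. In this case we also use the matrix
\begin{equation}\label{def-H}
H(N)=\sum_\fn\int_1^\infty\Lambda_\fn\circ\big(y^{w_\pi+\overline{w_{\pi'}}}\big)_{\pi,\pi'}\ V\Big(\frac{y\,\Nm\fn}N\Big)\frac{dy}y .
\end{equation}

\begin{prop}\label{prop-refl}
Let $S$ be a cluster, let $1/4<\theta\le1/2$, and suppose that $\vartheta\le\theta$. Put
\[
X=\sup_{1/2\le U\le Q}U^{-2\theta}\Delta(U).
\]
Then, for $N\ge Q^{1+\eta}$ and uniformly in $\theta$,
\begin{equation}\label{refl}
N^{-2\theta}\Delta(N)\ll Q^{3\ep}\big(N^{1-2\theta}+Q^{-\eta(4\theta-1)}X\big).
\end{equation}
If $\vartheta=\theta$, the same bound holds with $\|H(N)\|$ in place of $\Delta(N)$.
\end{prop}

The proof is in Section \ref{proof-refl}.

\section{Outline of the proof of the density theorems}\label{outline}

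Proposition \ref{prop-refl} bounds the sums longer than $Q^{1+\eta}$ in terms of those shorter than $Q$, with a saving. Each theorem comes from an inequality in the opposite direction.

\begin{lem}\label{lem-loop}
In the setting of Proposition \ref{prop-refl}, let $8\ep\le\eta(4\theta-1)$ and $N_1\ge Q^{1+\eta}$. Suppose that
\begin{equation}\label{converse}
X\ll Q^{\ep}\sup_{Q^{1+\eta}\le N\le N_1}N^{-2\theta}\Delta(N),
\end{equation}
or that $\vartheta=\theta$ and \eqref{converse} holds with $\|H(N)\|$ in place of $\Delta(N)$. Then $|S|\ll Q^{4\ep}N_1^{1-2\theta}$.
\end{lem}

\begin{proof}
Inserting \eqref{refl} in \eqref{converse} gives $X\ll Q^{4\ep}N_1^{1-2\theta}+Q^{-4\ep}X$. Since $X$ is finite and $Q$ is large, the last term can be moved to the left. Finally, $X\ge\Delta(1/2)=|S|$.
\end{proof}

We verify \eqref{converse} in two situations.
\begin{itemize}
\item If the archimedean parameters are far from tempered, the gain comes from the variable $y$ in \eqref{def-H}. This gives Lemma \ref{lem-arch}, which also removes the restriction $\vartheta\le\theta$ from the rest of the argument.
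\item If a polynomial is large on $S$, the gain comes from its powers. This gives Proposition \ref{prop-LV}.
\end{itemize}
We then construct a large polynomial from a non-tempered component at a finite place (Section \ref{sec-finite}), and from a zero (Section \ref{sec-zeros}).

\section{Details of the proof of the density theorems}\label{details}

\subsection{The archimedean parameters}\label{sec-arch}

\begin{lem}\label{lem-arch}
Let $1/4<\theta<1/2$. A cluster with $\vartheta\ge\theta$ has $O(Q^{1-2\theta+\eta})$ members.
\end{lem}

\begin{proof}
Let $N=Q^{1+\eta}$ and $1/2\le U\le Q$. The integrand in \eqref{def-H} is positive semidefinite. Keeping only $U<\Nm\fn\le2U$ and $N/U\le y\le2N/U$, we get
\[
H(N)\succeq G(U)\circ E\succeq0,\qquad
E_{\pi,\pi'}=\Big(\frac NU\Big)^{\omega}\,\frac{2^{\omega}-1}{\omega},\qquad\omega=w_\pi+\overline{w_{\pi'}}.
\]
On the polydisc of Lemma \ref{lem-sep} we have $|\omega-2\vartheta|\le\ep/2$. The reciprocal of the expression defining $E$ is holomorphic there, and is $O((N/U)^{-2\vartheta+\ep/2})$. We apply Lemma \ref{lem-sep} to this reciprocal, with $M=G(U)\circ E$, and obtain
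\[
U^{-2\vartheta}\Delta(U)\ll Q^{\ep}N^{-2\vartheta}\|H(N)\|.
\]
Lemma \ref{lem-loop}, with exponent $\vartheta$ and $N_1=N$, now gives $|S|\ll Q^{4\ep}N^{1-2\vartheta}\le Q^{1-2\theta+\eta}$.
\end{proof}

To deduce Theorem \ref{thm-Ram} for $v\mid\infty$, divide the set being counted into $O(1)$ clusters. Each of them has $\vartheta\ge\theta$.

\subsection{Large values}

\begin{prop}\label{prop-LV}
Let $S$ have fixed type, $1/4<\theta<1/2$ and $Q^{1/A}\le L\le Q^A$. Suppose that $Z\in\C^S$ satisfies
\[
ZZ^*\preceq G(L)\qquad\text{and}\qquad|Z_\pi|\ge L^{\theta}\ \text{ for all }\pi\in S.
\]
Then $|S|\ll(QL)^{1-2\theta}Q^{\eta}$.
\end{prop}

\begin{proof}
The hypotheses pass to subsets, so we may assume that $S$ is a cluster. By Lemma \ref{lem-arch}, we may assume that $\vartheta\le\theta$.

Let $1/2\le U\le Q$, and let $j$ be the least integer with $UL^j\ge Q^{1+\eta}$. Then $1\le j\le3A$ and $UL^j\le Q^{1+\eta}L$. Let $P$ be the diagonal matrix with entries $Z_\pi^j$. Schur's product theorem, Lemma \ref{lem-pos} (ii) and the divisor bound give
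\[
P\,G(U)P^*=G(U)\circ(ZZ^*)^{\circ j}\preceq G(U)\circ G(L)^{\circ j}
\preceq O(Q^{\ep})\sum_{i=0}^{j}G(2^iUL^j).
\]
Since $\|P^{-1}\|\le L^{-j\theta}$, the matrix on the left has norm at least $L^{2j\theta}\Delta(U)$. Hence
\[
U^{-2\theta}\Delta(U)\ll Q^{\ep}\max_{0\le i\le j}\,(2^iUL^j)^{-2\theta}\Delta(2^iUL^j).
\]
This is \eqref{converse} with $N_1=2^{3A}Q^{1+\eta}L$, and Lemma \ref{lem-loop} completes the proof.
\end{proof}

For Theorem \ref{thm-LV}, replace $S$ by the set being counted and take $Z_\pi=L^{-1/2}\sum a(\fn)\lambda_\pi(\fn)$. Lemma \ref{lem-pos} (iii), with $\pi_0$ trivial, and the Cauchy--Schwarz inequality give $|x^*Z|^2\le x^*G(L)x$ for all $x\in\C^S$. So Proposition \ref{prop-LV} applies with $\theta=\sigma-1/2$.

\subsection{The parameters at a finite place}\label{sec-finite}
Let $v=\fp$ be fixed, and assume that $\theta_\fp(\pi)\ge\theta$ for all $\pi\in S$. After dividing $S$ into at most $n$ parts, we may assume that $\Re z_i(\pi)\le-\theta$ for one index $i$ and all $\pi$.

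We use the variables $x_{\alpha,j}(\pi)$ of \eqref{def-x} below, with $\alpha=(\tau_i,a_i)$, and we put $e=e(\tau_i)$. Call them $x_1,\dots,x_m$, where $m\le n$ and $|x_1|$ is the largest. One of them is $\Nm\fp^{-ez_i(\pi)}$, so $|x_1|\ge\Nm\fp^{e\theta}$. Let $h_k(\pi)$ be their complete symmetric polynomial of degree $k$. Comparing coefficients in
\[
(1-x_1Y)^{-1}=\prod_{j=2}^m(1-x_jY)\sum_{k\ge0}h_k(\pi)Y^k
\]
shows that, for $k\ge n$,
\[
|x_1|^k\le\sum_{l=0}^{m-1}\binom{m-1}{l}|x_1|^l\,|h_{k-l}(\pi)|.
\]
Thus $|h_{k-l}(\pi)|\ge2^{-n}|x_1|^{k-l}$ for some $0\le l<n$. After one more division of $S$, the number $l$ does not depend on $\pi$.

Choose $k$ so that $\Nm\fp^{ek}\asymp Q^{\eta}$, and put $Z_\pi=h_{k-l}(\pi)$ and $L=\frac12\Nm\fp^{e(k-l)}$. As $h_{k-l}$ is a Schur polynomial, \eqref{Cauchy} gives $ZZ^*\preceq\Lambda_{\fp^{e(k-l)}}\preceq G(L)$. Also $|Z_\pi|\ge L^{\theta-\eta}$. Proposition \ref{prop-LV}, with a larger value of $A$, gives $|S|\ll Q^{1-2\theta+O(\eta)}$. This completes the proof of Theorem \ref{thm-Ram}.

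\subsection{The zeros}\label{sec-zeros}
Cover $[-T,T]$ by $O(T)$ intervals $[t,t+1]$ contained in it. By \eqref{window}, it is enough to bound $|S|$ when $\pi_0\notin S$ and every $L(s,\pi\times\wt\pi_0)$, $\pi\in S$, has a zero $\varrho=\beta+i\gamma$ with $\sigma\le\beta\le1$ and $t\le\gamma\le t+1$.

\subsubsection{Detecting a zero}
Put $Y=D^{1/(2\sigma)}Q^{2\eta}$ and
\[
M_\pi(s)=\sum_{\Nm\fm\le Q^\eta}\frac{\mu_{\pi\times\wt\pi_0}(\fm)}{\Nm\fm^s},\qquad
L(s,\pi\times\wt\pi_0)M_\pi(s)=1+\sum_{\Nm\fn>Q^\eta}\frac{c_\pi(\fn)}{\Nm\fn^s}.
\]
Write $\lambda_0=\lambda_{\pi_0\times\wt\pi_0}$. The diagonal entries in Lemma \ref{lem-pos} (iii) show that $|\lambda_{\pi\times\wt\pi_0}|^2$ and $|\mu_{\pi\times\wt\pi_0}|^2$ are at most $\lambda_{\pi\times\wt\pi}\lambda_0$. By \eqref{Li},
\begin{equation}\label{crude}
\sum_\fn|c_\pi(\fn)|\,\Nm\fn^{-1-\ep}\ll Q^{O(\ep)},\qquad M_\pi(s)\ll Q^{\eta+O(\ep)}\quad(\Re s\ge0).
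\end{equation}
Mellin inversion gives
\[
e^{-1/Y}+\sum_{\Nm\fn>Q^\eta}\frac{c_\pi(\fn)}{\Nm\fn^{\varrho}}e^{-\Nm\fn/Y}
=\frac1{2\pi i}\int_{(2)}L(\varrho+s,\pi\times\wt\pi_0)M_\pi(\varrho+s)\Gamma(s)Y^s\,ds.
\]
The zero cancels the pole of $\Gamma$ at $0$, so the line may be moved to $\Re s=\ep-\beta$. By \eqref{convexity} and \eqref{crude}, the integral is
\[
\ll Q^{\eta+O(\ep)}D^{1/2}Y^{-\sigma}\le Q^{-\eta/2+O(\ep)}.
\]
The terms with $\Nm\fn>YQ^\eta$ are negligible. Hence, for some $L=2^iQ^\eta\le YQ^\eta$, the terms with $L<\Nm\fn\le2L$ contribute $\gg1/\log Q$ in modulus.

To remove the dependence on $\varrho$, put $s_0=\sigma+it$ and expand $(\Nm\fn/L)^{s_0-\varrho}$ in powers of $\log(\Nm\fn/L)$. As $|s_0-\varrho|\le2$ and $|L^{s_0-\varrho}|\le1$, we get
\[
\sum_{k\ge0}\frac{2^k}{k!}|Z_\pi^{(k)}|\gg\frac1{\log Q},\qquad
Z_\pi^{(k)}=\sum_{L<\Nm\fn\le2L}\frac{c_\pi(\fn)}{\Nm\fn^{s_0}}\,e^{-\Nm\fn/Y}\Big(\log\frac{\Nm\fn}L\Big)^k.
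\]
By \eqref{crude}, the terms with $k>\log Q$ are negligible. At the cost of a factor $O(\log^2Q)$ in $|S|$, we may therefore fix $L$ and $k$ and assume that $|Z_\pi^{(k)}|\gg1/\log Q$ for all $\pi\in S$.

\subsubsection{Counting}
Let $c(\fn)$ be the vector $(c_\pi(\fn))_{\pi\in S}$. It is a sum of at most $d(\fn)$ entrywise products of two vectors from Lemma \ref{lem-pos} (iii). Parts (ii) and (iii) of that lemma give, for $x\in\C^S$ and $\Nm\fn\le2L$,
\[
|x^*c(\fn)|^2\ll Q^{\ep}(\lambda_0*\lambda_0)(\fn)\;x^*\Lambda_\fn x .
\]
By the Cauchy--Schwarz inequality and \eqref{Li},
\[
|x^*Z^{(k)}|^2\le B\;x^*G(L)x,\qquad\text{with }\ B\ll Q^{O(\ep)}L^{1-2\sigma}.
\]
Since $L\ge Q^\eta$, the vector $Z=B^{-1/2}Z^{(k)}$ satisfies the hypotheses of Proposition \ref{prop-LV}, with $\theta=\sigma-\frac12-\eta$ and a larger value of $A$. As $L\le D^{1/(2\sigma)}Q^{3\eta}$, we conclude that
\[
|S|\ll\big(QD^{1/(2\sigma)}\big)^{2(1-\sigma)}Q^{O(\eta)}.
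\]
This proves Theorem \ref{thm-zeros}.

\section{Complementary proofs}\label{complementary}

\subsection{Proof of Lemma \ref{lem-pos}}\label{proof-pos}
By multiplicativity and Schur's product theorem, it is enough to treat powers of a single prime $\fp$. Let $\alpha$ run over the pairs $(\tau,l)$, where $\tau$ is one of the chosen supercuspidals and $l\ge1$, and put $e_\alpha=e(\tau)$. To any $\pi$ we attach the variables
\begin{equation}\label{def-x}
x_{\alpha,j}(\pi)=\Nm\fp^{-e_\alpha\left(z_j(\pi)+\frac{a_j-l}2\right)},\qquad\text{for the $j$ with $\tau_j=\tau$ and $a_j\ge l$}.
\end{equation}
For $\pi\in\fF_n$ their total number is $\sum_ja_j\le n$. By \eqref{mult} and \eqref{Steinberg},
\[
L_\fp(s,\pi\times\wt\pi')=\prod_\alpha\prod_{i,j}\Big(1-x_{\alpha,i}(\pi)\,\overline{x_{\alpha,j}(\pi')}\,\Nm\fp^{-e_\alpha s}\Big)^{-1}.
\]
Let $\nu=(\nu_\alpha)$ be a collection of partitions, almost all empty. Put $\deg\nu=\sum e_\alpha|\nu_\alpha|$, and let $s_\nu(\pi)$ be the product of the Schur polynomials $s_{\nu_\alpha}$ in the variables $x_{\alpha,j}(\pi)$. Let $\nu^t$ be the collection of transposed partitions. The two Cauchy identities \cite[I.4]{Mac} give
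\begin{equation}\label{Cauchy}
\lambda_{\pi\times\wt\pi'}(\fp^k)=\sum_{\deg\nu=k}s_\nu(\pi)\overline{s_\nu(\pi')},\qquad
\mu_{\pi\times\wt\pi'}(\fp^k)=\sum_{\deg\nu=k}\pm\, s_\nu(\pi)\overline{s_{\nu^t}(\pi')},
\end{equation}
where the sign depends only on $\nu$.

Regard $s_\nu$ as a vector in $\C^S$. Then $\Lambda_{\fp^k}=\sum_{\deg\nu=k}s_\nu s_\nu^*$, which proves (i). Part (iii) follows from \eqref{Cauchy} with $\pi'=\pi_0$, by the Cauchy--Schwarz inequality.

For (ii), note that the number $r_\alpha$ of variables with index $\alpha$ is the same for all $\pi\in S$. So the nonzero $s_\nu$ are values of irreducible polynomial characters of the group $\prod_\alpha\GL_{r_\alpha}(\C)$, where $\sum r_\alpha\le n$. At most $(k+1)^n$ of these characters have degree at most $k$. By Weyl's formula, each of them has dimension at most $(k+1)^{n^2/2}$.

Let $\deg\nu=a$, $\deg\nu'=b$ and $a+b=k$. Decomposing the tensor product, we write the entrywise product $y$ of $s_\nu$ and $s_{\nu'}$ as a sum of at most $(k+1)^{n^2}$ vectors $s_{\nu''}$ of degree $k$, with repetitions allowed. Hence $yy^*\preceq(k+1)^{2n^2}\Lambda_{\fp^k}$. Summing over $\nu$ and $\nu'$ gives
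\[
\Lambda_{\fp^a}\circ\Lambda_{\fp^b}\preceq(k+1)^{2n^2+2n}\Lambda_{\fp^k},
\]
and (ii) follows. \qed

\subsection{The functional equation as an operation on matrices}
Let $\Phi(s)$ be the matrix whose $(\pi,\pi')$ entry is the factor multiplying $L(1-s,\wt\pi\times\pi')$ in \eqref{FE}.

\begin{lem}\label{lem-gamma}
Let $S$ and $\theta$ be as in Proposition \ref{prop-refl}, and fix $c\ge1$. Then $\Phi$ is holomorphic for $-c\le\Re s\le1-2\theta-\ep$. In this strip, for every matrix $M$,
\[
\|\Phi(s)\circ M\|\ll Q^{1-2\Re s+\ep}(1+|s|)^{O_c(1)}\|M\|.
\]
If $\vartheta=\theta$, the same is true after the $(\pi,\pi')$ entry of $\Phi(s)$ is divided by $s-w_\pi-\overline{w_{\pi'}}$.
\end{lem}

\begin{proof}
Apply \eqref{mult} to the $\varepsilon$-factors. At a prime $\fp$ there are integers $f_{ij}$, depending only on the type, such that
\[
\varepsilon_\fp(s,\pi\times\wt\pi')=\prod_{i,j}\varepsilon(s,\delta_i\times\wt\delta_j)\,\Nm\fp^{-f_{ij}z_i(\pi)}\,\Nm\fp^{-f_{ij}\overline{z_j(\pi')}}.
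\]
The archimedean $\varepsilon$-factors depend only on the type. It follows that $q(\pi,\pi')=q$ is constant on $S\times S$, and that $W(\pi,\pi')=u(\pi)u'(\pi')$ for some functions $u$ and $u'$. Since $|W|=1$, we may take $|u|=|u'|=1$. Thus the root numbers act by unitary diagonal matrices, and do not change the norm.

Let $\mu_\iota$ be the parameters of $L_\infty(s,\pi^0\times\wt\pi^0)$. By Section \ref{sec-local}, $\Re\mu_\iota\ge-2\vartheta\ge-2\theta$. The quotient of archimedean factors in \eqref{FE} is
\[
\prod_\iota\frac{\Gamma_\R(1-s+\overline{\mu_\iota}-a_\iota)}{\Gamma_\R(s+\mu_\iota+b_\iota)},
\]
where each $a_\iota$ and each $b_\iota$ is the sum of a coordinate of $z(\pi)-z(\pi^0)$ and a coordinate of $\overline{z(\pi')-z(\pi^0)}$.

Let these coordinates range over the polydisc of Lemma \ref{lem-sep}, so that $|a_\iota|,|b_\iota|\le\ep/2$. The argument of each numerator has real part at least $\ep/2$, and so the product is holomorphic. Conjugating that argument does not change the modulus. After this change the two arguments differ by a bounded amount, and Stirling's formula bounds the $\iota$-th quotient by
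\[
O\big((3+|\mu_\iota+i\Im s|)^{\frac12-\Re s+\frac\ep2}\big).
\]
The exponent is positive, because $\theta>1/4$. We multiply these bounds together with $q^{1/2-\Re s}$, use \eqref{def-Q}, and apply Lemma \ref{lem-sep}.

For the last assertion, the additional denominator has modulus at least $4\vartheta-1+\ep/2\ge\ep/2$ on the same polydisc.
\end{proof}

\subsection{Proof of Proposition \ref{prop-refl}}\label{proof-refl}
Let $\mathbf L(s)$ be the matrix with entries $L(s,\pi\times\wt\pi')$. By Lemma \ref{lem-pos} (i),
\[
0\preceq G(N)\preceq\sum_\fn\Lambda_\fn V\Big(\frac{\Nm\fn}N\Big)=\frac1{2\pi i}\int_{(2)}\mathbf L(s)\wt V(s)N^s\,ds.
\]
Move the line to $\Re s=-c$, where $c$ is large. The residue at $s=1$ is a diagonal matrix, of norm $O(NQ^\ep)$ by \eqref{Li}. On the new line we apply \eqref{FE}. The dual series converges absolutely, and the integral becomes the sum over $U=\frac12,1,2,4,\dots$ of
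\[
I(U)=\frac1{2\pi i}\int_{(-c)}\Phi(s)\circ\Big(\sum_{U<\Nm\fn\le2U}\overline{\Lambda_\fn}\,\Nm\fn^{s-1}\Big)\wt V(s)N^s\,ds.
\]
By Lemma \ref{lem-gamma}, the line in $I(U)$ may be moved to any abscissa $x$ with $-c\le x\le1-2\theta-\ep$. That lemma and \eqref{phases} then give
\begin{equation}\label{IU}
\|I(U)\|\ll Q^{1-2x+\ep}N^xU^{x-1}\Delta(U).
\end{equation}

For $U>Q$ we take $x=-c$. Bounding the norm by the trace and using \eqref{Li}, we have $\Delta(U)\ll Q^{O(1)}U^{1+\ep}$. Since $N\ge Q^{1+\eta}$, these terms add up to $O(Q^{O(1)-c\eta})$, where the $O(1)$ does not depend on $c$. This is $O(1)$ once $c$ is large.

For $U\le Q$ we take $x=1-2\theta-\ep$. Then \eqref{IU} gives
\[
\|I(U)\|\ll Q^{3\ep}\Big(\frac QN\Big)^{4\theta-1}N^{2\theta}U^{-\ep}X\le Q^{3\ep-\eta(4\theta-1)}N^{2\theta}U^{-\ep}X.
\]
Summing over $U$ proves \eqref{refl}.

Finally, suppose that $\vartheta=\theta$, and write $\omega=w_\pi+\overline{w_{\pi'}}$. Mellin inversion in \eqref{def-H} gives
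\[
H(N)_{\pi,\pi'}=\frac1{2\pi i}\int_{(2)}\frac{L(s,\pi\times\wt\pi')}{s-\omega}\,\wt V(s)N^s\,ds .
\]
The term $\delta_{v,i}\times\wt\delta_{v,i}$ in \eqref{mult} shows that $L_\infty(s,\pi\times\wt\pi')$ contains the factor $\Gamma_\R(s-\omega)$. Since $0<\Re\omega<1$, the completed $L$-function is holomorphic at $\omega$, and therefore $L(\omega,\pi\times\wt\pi')=0$. So the integrand has no pole at $\omega$. By \eqref{LRS} we have $|1-\omega|\gg1$, and the residue at $s=1$ is again $O(NQ^\ep)$. The rest of the argument is unchanged, by the last assertion of Lemma \ref{lem-gamma}. \qed

\end{document}
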